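\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Bs}{\mathsf{B}}
\newcommand{\Ks}{\mathsf{K}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\tp}{\tilde{p}}
\newcommand{\ot}{\otimes}
\newcommand{\no}[1]{{:}\,#1\,{:}}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
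\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}
\allowdisplaybreaks

\begin{document}

\title{On the coset realization of deformed $\mathcal{W}$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an action of the deformed $\Wc$-algebra of a simply-laced Lie algebra on the tensor product of a highest weight module and the basic module for the quantum affine algebra, which commutes with the diagonal action. Moreover, we prove that in the integrable case all multiplicity spaces are irreducible. This establishes the quantum Goddard--Kent--Olive construction in types $A$, $D$, $E$ for every $q$ which is not a root of unity.
\end{abstract}

\maketitle

\section{Introduction}

The coset construction of Goddard, Kent and Olive \cite{GKO} is one of the basic sources of vertex algebras and their modules. It was used to obtain the discrete series of the Virasoro algebra from the representation theory of $\widehat{\mathfrak{sl}}_2$. Its extension to higher rank remained a conjecture for thirty years, until it was proved by Arakawa, Creutzig and Linshaw \cite{ACL}.

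Let $\g$ be a simply-laced simple Lie algebra, and let $L_k(\lambda)$ be the integrable irreducible $\hat{\g}$-module of level $k$ and highest weight $\lambda$. Its tensor product with the basic module decomposes as
\begin{equation}\label{intro1}
L_k(\lambda)\ot L_1(0)=\bigoplus_\mu L_{k+1}(\mu)\ot\Omega_{\lambda\mu}.
\end{equation}
By \cite{ACL}, the spaces $\Omega_{\lambda\mu}$ are irreducible modules for the principal $\Wc$-algebra of $\g$.

The decomposition \eqref{intro1} persists for the quantum affine algebra $U_q(\hat\g)$, where the $\Omega_{\lambda\mu}$ describe the states of solvable face models \cite{JMO}. The $\Wc$-algebra has a deformation as well \cite{SKAO,AKOS,FF,FR}. It is defined inside a deformed Heisenberg algebra by means of screening operators, with no reference to \eqref{intro1}. The free field approach to face models \cite{LP,AJMP} leads one to expect that the deformed $\Wc$-algebra acts on the $\Omega_{\lambda\mu}$, and that it acts irreducibly. For $\g=\mathfrak{sl}_2$, an action was constructed by Jimbo and Shiraishi \cite{JS}. To our knowledge, the problem has remained open in higher rank. In this paper we solve it for all simply-laced $\g$.

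Our starting point is the work of Butorac and Ko\v{z}i\'c \cite{BK}. They obtain a deformed Heisenberg algebra, in the rational case, by truncating the commutation relation for the quantum current of Reshetikhin and Semenov-Tian-Shansky \cite{RS}. We relate the full trigonometric quantum current to a deformed Heisenberg algebra, at numerical values of $q$. For a module $M$ of level $k$ and the basic module $\Fc$, we consider the series
\begin{equation}\label{intro2}
T_i(z)=\tr_{V_i}\Big(K_{-2\rho}\,R_i(z)\,L^+_M(xz)\,L^-_{M\ot\Fc}(q^{-k}xz)\Big),\qquad x=q^{2(k+h^\vee)+1}.
\end{equation}
Here $V_i$ is a fundamental module and $L^\pm$ are the usual $L$-operators. The operator $R_i(z)$ moves $V_i$ past $\Fc$ and shifts its spectral parameter by $x$. The universal $R$-matrix provides only the shifts $q^{\pm1}$. At level one, however, every shift is possible, and it can be chosen so that the trace commutes with $U_q(\hat\g)$ although the level is not critical.

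In Section \ref{sec2}, we construct the operators $R_i(z)$ and the currents \eqref{intro2}. In Section \ref{sec3}, we show that these currents generate the deformed $\Wc$-algebra $\Wc_{\mathsf q,\mathsf t}(\g)$ with $\mathsf q=q^{k+h^\vee}$ and $\mathsf t=q^{k+h^\vee+1}$; see Theorem \ref{mainthm}. By this algebra we mean, as is customary, the algebra generated by the fundamental fields. In Section \ref{sec4}, we prove that the $\Omega_{\lambda\mu}$ are irreducible and, for fixed $\lambda$, pairwise nonisomorphic; see Theorem \ref{mainthm2}. Thus the deformed $\Wc$-algebra is dense in the commutant of $U_q(\hat\g)$. This also determines the characters of the deformed minimal series.

We should mention which ingredients come from earlier work. The idea of writing an $L$-operator as a product of two vertex operators is due to Miki \cite{M}. For $\g=\mathfrak{sl}_2$, the operators \eqref{Tt} below are the deformed Virasoro currents found by Bershtein and Gonin \cite{BG}; see also \cite{BG2} for a related construction in type $A$. The proof of Theorem \ref{comm} adapts the construction of central elements in \cite{RS,DE}. The existence of the fundamental fields in simply-laced types is known \cite{Ne,KP}; see also \cite{As}. The determinant formula \eqref{kac} was given by Bouwknegt and Pilch \cite{BP}. We derive both in the form which we need.

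\section{Coset currents}\label{sec2}

In Subsection \ref{s21}, we fix the notation and state the known results which we use. In Subsection \ref{s22}, we construct the operators $R_i(z)$. In Subsection \ref{s23}, we introduce the coset currents and compute their action on singular vectors.

\subsection{Quantum affine algebra}\label{s21}

Fix $q\in\CC^\times$ which is not a root of unity, along with a value of $\log q$, and put $[n]=(q^n-q^{-n})/(q-q^{-1})$. Let $\g$ have rank $\ell$, root system $\Phi$, simple roots $\alpha_i$, fundamental weights $\omega_i$, root and weight lattices $Q\subset P$, highest root $\theta$, Weyl vector $\rho$ and Coxeter number $h^\vee$. All roots satisfy $(\alpha,\alpha)=2$. Let $\alpha_0=\delta-\theta$. An element $\beta=\bar\beta+n\delta$ of $Q\oplus\ZZ\delta$ has degree $n$ and height $\hgt\beta=(\rho,\bar\beta)+nh^\vee$.

The algebra $U=U_q(\hat\g)=U^-U^0U^+$ has the Chevalley generators $E_j,F_j$ for $0\leqslant j\leqslant\ell$, the Cartan generators $K_\nu$ for $\nu\in P$, and the central generators $C^{\pm1}$. We put $K_{\bar\beta+n\delta}=C^nK_{\bar\beta}$ and $K_j=K_{\alpha_j}$, and we use the coproduct
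\[
\Delta(E_j)=E_j\ot1+K_j\ot E_j,\qquad \Delta(F_j)=F_j\ot K_j^{-1}+1\ot F_j .
\]
From now on, levels are written multiplicatively: a module is of \emph{level $c$} if $C$ acts as $c\in\CC^\times$. It is \emph{restricted} if every vector is killed by almost all weight spaces $U^+_\beta$. A vector is \emph{singular} if it is killed by all $E_j$.

Let $(V,\pi)$ be a finite-dimensional module of type $1$. The module $V(z)$ is given by $\pi_z(u)=z^{\deg u}\pi(u)$. For any module $X$, we realize both $V(z)\ot X$ and $X\ot V(z)$ on the space $V\ot X$, by means of
\[
\Delta_z=(\pi_z\ot1)\Delta\qquad\text{and}\qquad\Delta'_z=(\pi_z\ot1)\Delta^{\rm op}.
\]
An element $t$ of the torus $H=\Hom(P,\CC^\times)$ acts on the weight space $V_\nu$ as $t(\nu)$. For $a\in\CC^\times$ and $\gamma\in Q$, the element $a^\gamma\in H$ is given by $\nu\mapsto a^{(\gamma,\nu)}$.

\smallskip
\noindent\textbf{(A) $L$-operators.} Let $\Theta\in1+\prod_{\beta>0}U^-_{-\beta}\ot U^+_\beta$ be the quasi-$R$-matrix \cite[Ch.~4]{L}, and let $\kappa$ act on $V_\nu\ot X$ as $1\ot K_{-\nu}$. For a restricted module $X$ of level $c$, put
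$L^+_X(z)=(\pi_z\ot1)(\Theta_{21})\kappa$ and $L^-_X(z)=(\pi_z\ot1)(\Theta)\kappa$. The first is a power series in $z$, and the second is a polynomial in $z^{-1}$ on each vector. The defining property of $\Theta$ gives
\begin{equation}\label{Lpm}
\Delta'_z(u)L_X^+(z)=L_X^+(z)\Delta_{z/c}(u),\qquad \Delta_z(u)L_X^-(z)=L_X^-(z)\Delta'_{z/c}(u).
\end{equation}

\smallskip
\noindent\textbf{(B) Drinfeld coproduct.} Let $e_j(w)=\sum e_{j,n}w^{-n}$, $f_j(w)=\sum f_{j,n}w^{-n}$ and $h_{j,n}$, where $1\leqslant j\leqslant\ell$, be the Drinfeld generators \cite{Be}. Our $h_{j,n}$ is $C^{n/2}$ times the usual generator, so that $h_{j,\pm n}\in U^\pm$ for $n>0$. Put
\[
\varphi_j^\pm(w)=K_j^{\pm1}\exp\Big(\pm(q-q^{-1})\sum_{n>0}h_{j,\pm n}w^{\mp n}\Big).
\]
With $C_1=C\ot1$, $C_2=1\ot C$ and $n>0$, the Drinfeld coproduct is given by
\begin{gather*}
\Delta^D(h_{j,n})=h_{j,n}\ot1+C^n\ot h_{j,n},\qquad \Delta^D(h_{j,-n})=h_{j,-n}\ot C^{-n}+1\ot h_{j,-n},\\
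\Delta^D(e_j(w))=e_j(w)\ot1+\varphi^-_j(C_1w)\ot e_j(C_1w),\\
\Delta^D(f_j(w))=1\ot f_j(w)+f_j(C_2w)\ot\varphi_j^+(C_2w).
\end{gather*}
Let $J$ be the factor of $\Theta$ which corresponds to the roots $\alpha+n\delta$ with $\alpha>0$ and $n\geqslant0$. Thus $J=1+\sum J_\beta$, where $J_\beta\in U^-_{-\beta}\ot U^+_\beta$ and $\beta$ runs over the nonempty sums of these roots. By Khoroshkin and Tolstoy \cite{KT}, see also \cite{EKP},
\begin{equation}\label{twist}
\Delta(u)J=J\Delta^D(u)\qquad\text{and}\qquad(\Delta\ot1)(J)\,J_{12}=(1\ot\Delta)(J)\,J_{23}.
\end{equation}

\smallskip
\noindent\textbf{(C) Braid operators.} Let $\Bs_j$ be Lusztig's operator $T''_{j,1}$ on integrable modules. By \cite[5.3.4]{L}, it acts on a tensor product as
\begin{equation}\label{braid}
(\Bs_j\ot\Bs_j)\Big(1+\sum_{n>0}b_n\,F_j^n\ot E_j^n\Big)\quad\text{for some }b_n\in\CC.
\end{equation}
For $\gamma\in Q$, let $\Bs_\gamma$ be the product of the $\Bs_j$ along a reduced word for the translation $\nu\mapsto\nu-(\nu,\gamma)\delta$. If $\gamma$ is dominant, then $\Bs_\gamma$ commutes with all $h_{j,n}$ \cite{Be}.

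\smallskip
\noindent\textbf{(D) Basic module.} Let $A(u)$ be the Cartan matrix of $\g$ with the diagonal entries replaced by $u+u^{-1}$. It is invertible unless $u$ is a root of unity. The basic module $\Fc=\bigoplus_{\gamma\in Q}\Fc_\gamma$ is of level $q$. By \cite{FJ}, each $\Fc_\gamma$ is the Fock module for
\[
[h_{i,n},h_{j,-n}]=\tfrac1n\,[n]^2A_{ij}(q^n).
\]
Its vacuum vector $\vac_\gamma$ is extremal, of weight $\Lambda_0+\gamma-\frac12(\gamma,\gamma)\delta$. We identify all $\Fc_\gamma$ with $\Fc_0$. Up to nonzero constants, the currents $\Fc_\gamma\to\Fc_{\gamma\pm\alpha_j}$ are
\begin{equation}\label{FJ}
\begin{aligned}
e_j(w)&=w^{1+(\gamma,\alpha_j)}\exp\Big(\sum_{n>0}\frac{h_{j,-n}}{[n]}w^n\Big)\exp\Big(-\sum_{n>0}\frac{h_{j,n}}{[n]}(qw)^{-n}\Big),\\
f_j(w)&=w^{1-(\gamma,\alpha_j)}\exp\Big(-\sum_{n>0}\frac{h_{j,-n}}{[n]}(qw)^n\Big)\exp\Big(\sum_{n>0}\frac{h_{j,n}}{[n]}w^{-n}\Big).
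\end{aligned}
\end{equation}
Let $\Fc_{\gamma,n}\subset\Fc_\gamma$ be the subspace which lies $n$ degrees below $\vac_\gamma$. Its weight $\xi$ satisfies $(\xi,\xi)=-2n$. Its dimension is the number $d(n)$ of $\ell$-colored partitions of $n$, and we put $d(n)=0$ for $n<0$. For an operator $N$ on $\Fc$, we denote by $\ev{N}_\gamma$ the coefficient of $\vac_\gamma$ in $N\vac_\gamma$.

\smallskip
\noindent\textbf{(E) Fundamental modules.} On a finite-dimensional module put $\eta_{j,n}=\frac{n}{[n]}\pi(h_{j,n})$. Let $\Hc\subset\End V$ be the commutative algebra generated by the $\eta_{j,n}$ and $H$. We normalize the fundamental module $V_i$ so that $\eta_{j,n}$ acts on its highest weight vector as $\delta_{ij}$.

The module $V_i$ contains a nonzero vector killed by $E_1,\ldots,E_\ell$ and $E_0^2$. Indeed, by \cite{K,FL}, the product of the highest element of the crystal $B(\Lambda_0)$ with the crystal of $V_i$ is a Demazure crystal. Hence the crystal of $V_i$ has an element $b$ with $\varepsilon_j(b)\leqslant\delta_{j0}$ for all $j$, and we take the corresponding upper global basis vector. This statement specializes from $\CC(q)$ to our value of $q$, as $\dim V_i$ does not depend on $q$ \cite{FM}.

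\smallskip
\noindent\textbf{(F) Verma modules.} For a character $\lambda$ of $U^0$, let $M(\lambda)$ be the Verma module with the highest weight vector $v_\lambda$. If $U^-_{-\beta}v_\lambda$ contains a nonzero singular vector, then
\begin{equation}\label{casimir}
\lambda(K_\beta)^2\,q^{2\hgt\beta-(\beta,\beta)}=1.
\end{equation}
If $\beta$ is a positive real root, $r\geqslant1$ and
\begin{equation}\label{wall}
\lambda(K_\beta)^2\,q^{2\hgt\beta}=q^{2r},
\end{equation}
then $M(\lambda)$ has a Verma submodule generated by a vector in $U^-_{-r\beta}v_\lambda$. These are the quantum versions of the results of Kac and Kazhdan; see, e.g., \cite[Ch.~4]{J}.

\subsection{Exchange operators}\label{s22}

\begin{defn}
An \emph{exchange operator} for $V$ with the \emph{shift} $x\in\CC^\times$ is a series $R(z)=\sum_{n\in\ZZ}R_nz^{-n}$, where $R_n\in\End V\ot\End\Fc$ is of degree $n$ on $\Fc$, such that
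\begin{equation}\label{exch}
R(z)\,\Delta_{xz}(u)=\Delta'_z(u)\,R(z)\quad\text{for all }u\in U.
\end{equation}
\end{defn}

Thus $R(z)$ is an intertwiner $V(xz)\ot\Fc\to\Fc\ot V(z)$. For example, $L^+_\Fc(z)$ is an exchange operator with the shift $q^{-1}$.

Consider a product $N=R^{(1)}(z_1)\cdots R^{(m)}(z_m)$ of exchange operators for $V^{(1)},\ldots,V^{(m)}$ with a common shift $x$. Write $\mathbf V(z)=V^{(1)}(z_1)\ot\cdots\ot V^{(m)}(z_m)$. Then $N$ is an intertwiner $\mathbf V(xz)\ot\Fc\to\Fc\ot\mathbf V(z)$.

\begin{lem}\label{lbraid}
The operator $\ev N_0$ commutes with $U_q(\g)$. For any $\gamma\in Q$ we have
\[
\ev N_\gamma=\Bs_\gamma\,x^\gamma\ev N_0\,\Bs_\gamma^{-1},
\]
where $\Bs_\gamma$ acts on $\mathbf V(z)$.
\end{lem}

\begin{proof}
The first claim holds because $\vac_0$ spans a trivial direct summand of the $U_q(\g)$-module $\Fc$. Let $v\in\Fc$ be an extremal vector with $E_jv=0$, and let $v^*$ be the dual functional, so that $v^*F_j=0$. The second factor in \eqref{braid} acts trivially on $\mathbf V\ot v$. It also acts trivially, from the right, on $v^*\ot\mathbf V^*$. Since $N$ commutes with $\Bs_j$, we get
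\[
\ev N_{\Bs_jv}\,\Bs_j=\Bs_j\,\ev N_v ,
\]
where the brackets denote the diagonal matrix elements at the indicated vectors. Start from $\vac_0$ and iterate along the reduced word which defines $\Bs_\gamma$. This gives
\[
\ev N_\gamma\,\Bs_\gamma|_{\mathbf V(xz)}=\Bs_\gamma|_{\mathbf V(z)}\,\ev N_0.
\]
The operator $\Bs_\gamma$ preserves each weight space $\mathbf V_\nu$ and acts there as an element of $U$ of degree $-(\nu,\gamma)$. Hence $\Bs_\gamma|_{\mathbf V(xz)}=\Bs_\gamma|_{\mathbf V(z)}\,x^{-\gamma}$, and the lemma follows.
\end{proof}

For an exchange operator $R(z)$ define
\[
R^D(z)=(\pi_z\ot1)(J_{21})^{-1}\,R(z)\,(\pi_{xz}\ot1)(J).
\]
The left factor consists of creation operators on $\Fc$ and the right one of annihilation operators, so all matrix elements are finite sums. If $\gamma$ is dominant, then $\gamma+\bar\beta$ is longer than $\gamma$ for every $\beta$ which occurs in $J$. Therefore,
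\begin{equation}\label{dom}
\ev{R^D(z)}_\gamma=\ev{R(z)}_\gamma\quad\text{for all dominant }\gamma\in Q.
\end{equation}
By \eqref{twist}, $R^D=R^D(z)$ satisfies \eqref{exch} with $\Delta$ replaced by $\Delta^D$. In particular,
\begin{align}
R^D\big(\pi_{xz}(e_j(w))+\pi_{xz}(\varphi^-_j(w))\,e_j(w)\big)&=\big(e_j(w)+\pi_z(e_j(qw))\,\varphi_j^-(qw)\big)R^D,\label{rele}\\
R^D\big(f_j(w)+\pi_{xz}(f_j(qw))\,\varphi^+_j(qw)\big)&=\big(\pi_z(f_j(w))+\pi_z(\varphi_j^+(w))\,f_j(w)\big)R^D,\label{relf}
\end{align}
where the generators written without $\pi$ act on $\Fc$.

For $a\in\Hc$ put $W[a]=\tr_V\big(aR^D(z)\big)$. This series preserves each $\Fc_\gamma$. The relations for $h_{j,\pm n}$, with $n>0$, give
\begin{equation}\label{relh}
\begin{aligned}
\big[h_{j,n},W[a]\big]&=\tfrac{[n]}{n}\,(x^n-q^n)\,z^n\,W[a\eta_{j,n}],\\
\big[h_{j,-n},W[a]\big]&=\tfrac{[n]}{n}\,\big((qx)^{-n}-1\big)\,z^{-n}\,W[a\eta_{j,-n}].
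\end{aligned}
\end{equation}

\begin{pro}\label{exist}
For every $i$ and $x\in\CC^\times$ there exists a unique exchange operator $R_i(z)$ for $V_i$ with the shift $x$ such that $G_i=\ev{R_i(z)}_0$ fixes the highest weight vector. Its matrix elements are Laurent polynomials in $x$.
\end{pro}

\begin{proof}
Let $R(z)$ be an exchange operator for $V=V_i$. By Lemma \ref{lbraid}, $\ev R_0$ has the same eigenvalue $g$ on the highest and on the lowest weight vector. We claim that $g=0$ implies $R(z)=0$.

Let $v_-$ be the lowest weight vector, $v_-^*$ the dual functional and $a\in\Hc$ the projection onto $\CC v_-$. The nontrivial terms of the two twists kill $v_-$ and $v_-^*$, respectively. Hence $W[a]=v_-^*R^Dv_-=v_-^*Rv_-$. If $g=0$, Lemma \ref{lbraid} gives $\ev{W[a]}_\gamma=0$ for all $\gamma$. As $a\eta_{j,n}$ is a multiple of $a$, \eqref{relh} then gives $W[a]=0$.

Consider the largest $\Hc$-submodule of $V$ on which $v_-^*R^D$ vanishes. It contains $v_-$. Since $v_-^*\pi(e_{j,n})=0$, it is stable under all $e_{j,n}$ by \eqref{rele}, so it equals $V$. Next, consider the largest $\Hc$-stable subspace of $V^*$ which kills $R^D$ from the left. It contains $v_-^*$, and it is stable under all $f_{j,n}$ by \eqref{relf}, so it equals $V^*$. Thus $R^D=0$ and $R=0$. This proves the claim, and with it the uniqueness.

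We turn to the existence. Relations \eqref{exch} for $u=F_j$ and $u=E_j$ express $R(1\ot F_j)$ and $(1\ot E_j)R$ through the remaining terms. By induction on heights, every matrix element of $R$ is a $\CC[x^{\pm1}]$-linear function of $G=\ev R_0$. Hence \eqref{exch} is equivalent to a system of linear equations for $G\in\End V$ with coefficients in $\CC[x^{\pm1}]$.

This system has a nonzero solution over $\CC((x))$. Indeed, let $\Fc'$ be the integrable irreducible module of level $q$ whose finite weights lie in $\omega_i+Q$. Apply (E) to $V$ and to its contragredient module, which is again fundamental. The existence theorem for vertex operators \cite{DJO} then gives nonzero intertwiners
\[
\Psi_1\colon V(x)\ot\Fc\to\Fc'((x))\qquad\text{and}\qquad\Psi_2\colon\Fc'\to\widehat\Fc\ot V,
\]
where $\widehat\Fc$ is the completion with respect to the degree. The coefficients of the image of $\Psi_1$ span $\Fc'$, so $\Psi_2\Psi_1\neq0$.

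Consequently, the system has a nonzero solution over $\CC(x)$. Rescale it so that its entries are Laurent polynomials with no common zero in $\CC^\times$. By the claim, its eigenvalue $g(x)$ does not vanish on $\CC^\times$. Hence $g(x)$ is a unit in $\CC[x^{\pm1}]$, and we may divide by it.
\end{proof}

\subsection{Currents $T_i(z)$}\label{s23}

For a level $c\in\CC^\times$ we set, from now on,
\[
p=c^2q^{2h^\vee},\qquad x=qp,\qquad\tp=q^2p .
\]
Let $M$ be a restricted module of level $c$. Define
\[
T_i(z)=\tr_{V_i}\big(K_{-2\rho}\,\Lc\big),\qquad\text{where}\qquad\Lc=R_i(z)\,L^+_M(xz)\,L^-_{M\ot\Fc}(xz/c)
\]
and $K_{-2\rho}$ acts on $V_i$. The operators $R_i$ and $L_M^+$ act on different factors of $M\ot\Fc$. Hence $T_i(z)$ maps $M\ot\Fc$ to $(M\ot\Fc)((z))$. It is natural in $M$.

\begin{thm}\label{comm}
The coefficients of $T_i(z)$ commute with the action of $U$ on $M\ot\Fc$.
\end{thm}

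\begin{proof}
The module $M\ot\Fc$ is of level $cq$. By \eqref{Lpm} and \eqref{exch}, we have $\Delta'_z(u)\Lc=\Lc\Delta'_b(u)$ with $b=xz/(c^2q)=q^{2h^\vee}z$. Let $S$ be the antipode. One checks on the generators that
\[
K_{-2\rho}\,\pi_z(u)=\pi_b(S^2u)\,K_{-2\rho}.
\]
Using $1\ot u=\sum S^{-1}(u_{(3)})u_{(2)}\ot u_{(1)}$ and the cyclic property of the trace, we find
\begin{align*}
u\,T_i(z)&=\sum\tr\big(K_{-2\rho}\,\pi_z(S^{-1}u_{(3)})\,\Lc\,\pi_b(u_{(2)})\big)\,u_{(1)}\\
&=\sum\tr\big(K_{-2\rho}\,\Lc\,\pi_b(u_{(2)}Su_{(3)})\big)\,u_{(1)}=T_i(z)\,u.\qedhere
\end{align*}
\end{proof}

For $t\in H$ introduce the series
\begin{equation}\label{Tt}
T_i^t(z)=\tr_{V_i}\big(t\,R_i(z)\big),
\end{equation}
which preserves each $\Fc_\gamma$. For a character $\lambda$ of $U^0$ of level $c$ and for $\gamma\in Q$, let $\lambda_\gamma$ be the character by which $U^0$ acts on $v_\lambda\ot\Fc_\gamma$. Define $\tau_{\lambda,\gamma}\in H$ by
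\[
\tau_{\lambda,\gamma}(\nu)=\lambda(K_\nu)^{-2}\,q^{-(2\rho,\nu)}\,p^{(\gamma,\nu)}.
\]

Let $M$ be a quotient of $M(\lambda)$, or the contragredient of such a quotient. Denote by $\epsilon\colon M\ot\Fc\to\Fc$ the map which takes the coefficient of $v_\lambda$.

\begin{lem}\label{lsing}
For any singular vector $v\in M\ot\Fc$ with the character $\lambda_\gamma$ we have
\[
\epsilon\big(T_i(z)v\big)=T_i^t(z)\,\epsilon(v),\qquad\text{where}\qquad t\,x^\gamma=\tau_{\lambda,\gamma}.
\]
\end{lem}

\begin{proof}
On $V_\nu\ot v$ the operator $L^-_{M\ot\Fc}$ acts as $\lambda(K_\nu)^{-1}q^{-(\gamma,\nu)}$. After applying $\epsilon$, only the factor $\kappa$ of $L_M^+$ survives, and it contributes $\lambda(K_\nu)^{-1}$. Thus the formula holds with $t(\nu)=\lambda(K_\nu)^{-2}q^{-(2\rho+\gamma,\nu)}$.
\end{proof}

We shall combine the lemma with the following standard form of Frobenius reciprocity. Let $I\subseteq\{0,\ldots,\ell\}$, possibly empty, and suppose that $F_j^{r_j}v_\lambda$ is singular for each $j\in I$. Let $M$ be the contragredient of the quotient of $M(\lambda)$ by these vectors. Then $\epsilon$ induces a bijection
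\begin{equation}\label{frob}
\{\text{singular vectors in }M\ot\Fc\}\ \xrightarrow{\ \sim\ }\ \{v\in\Fc\,:\,E_j^{r_j}v=0\text{ for all }j\in I\}.
\end{equation}

\section{Deformed $\Wc$-algebra}\label{sec3}

In Subsection \ref{s31}, we recall the deformed Heisenberg algebra and its screening currents. In Subsection \ref{s32}, we obtain the fundamental fields from the operators $R_i^D(z)$. The main result of this section is stated in Subsection \ref{s33} and proved in Subsection \ref{s34}.

\subsection{Deformed Heisenberg algebra}\label{s31}

Define the operators $a_{j,n}$ and $y_{j,n}$ on $\Fc_0$ by
\[
a_{j,-n}=\frac{x^n-q^n}{[n]}\,h_{j,-n},\qquad a_{j,n}=\frac{1-\tp^{-n}}{[n]}\,h_{j,n},\qquad a_{i,\pm n}=\sum_jA_{ij}(q^n)\,y_{j,\pm n},
\]
where $n>0$. They satisfy
\begin{equation}\label{heis}
[a_{i,n},a_{j,-n}]=\frac{\varkappa_n}{n}\,A_{ij}(q^n),\qquad\text{where}\qquad\varkappa_n=x^n+x^{-n}-q^n-q^{-n}.
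\end{equation}
Put $\mathsf q=cq^{h^\vee}$ and $\mathsf t=cq^{h^\vee+1}$. Then $\varkappa_n=(\mathsf q^n-\mathsf q^{-n})(\mathsf t^n-\mathsf t^{-n})$ and $q=\mathsf t/\mathsf q$, so \eqref{heis} are the relations of the Heisenberg algebra of Frenkel and Reshetikhin \cite{FR}. For $\tau\in H$, let $\Pi_\tau$ be the space $\Fc_0$ equipped with the series
\[
Y_j(z)=\tau(\omega_j)\,\no{\exp\Big(\sum_{n\neq0}y_{j,n}z^{-n}\Big)}.
\]
A \emph{field} is a finite linear combination of normally ordered products of the $Y_j(az)^{\pm1}$, with $a\in q^\ZZ$, and their derivatives.

Suppose that $p$ and $\tp$ are not roots of unity. Then the $\Pi_\tau$ are the Fock modules for \eqref{heis}. Define
\begin{align*}
S_j^-(w)&=\no{\exp\Big(\sum_{n\neq0}\frac{a_{j,n}}{\tp^{-n}-1}(qw)^{-n}\Big)}\ \colon\ \Pi_\tau\to\Pi_{\tau p^{\alpha_j}},\\
S_j^+(w)&=\no{\exp\Big(\sum_{n\neq0}\frac{a_{j,n}}{1-p^{-n}}\,w^{-n}\Big)}\ \colon\ \Pi_\tau\to\Pi_{\tau\tp^{-\alpha_j}}.
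\end{align*}
Up to a rescaling of $w$, these are the screening currents of \cite{FR} with the complex powers of $w$ removed. A field $W(z)$ \emph{commutes with the screenings} if, for all $j$ and $\tau$,
\begin{align}
[W(z),S^-_j(w)]&=\tau(\alpha_j)\,p\,Z^-(\tp w)-Z^-(w),\label{scr1}\\
[W(z),S^+_j(w)]&=\tau(\alpha_j)^{-1}\tp\,Z^+(pw)-Z^+(w)\label{scr2}
\end{align}
for some series $Z^\pm(w)$ which are annihilated by a nonzero polynomial in $w/z$. Once the powers of $w$ are restored, the right-hand sides become total differences.

\subsection{Fundamental fields}\label{s32}

Introduce the series on $\Pi_\tau$,
\begin{equation}\label{Wi}
W_i(z)=\sum_{n\in\ZZ}W_{i,n}z^{-n}=\tr_{V_i}\Big(\tau\,G_i\,\no{\exp\Big(\sum_{j}\sum_{n\neq0}\eta_{j,-n}\ot y_{j,n}\,z^{-n}\Big)}\Big).
\end{equation}
By Nakajima's realization of $V_i$ \cite{N}, the operator $\eta_{j,n}$ is the multiplication by the $n$-th Adams operation of a fixed $K$-theory class. So it is a finite sum $\sum n^ka^nN_{j,a,k}$ over $k\geqslant0$ and $a\in q^\ZZ$. Here the $N_{j,a,k}$ commute, the $N_{j,a,0}$ are semisimple with integer eigenvalues, and the others are nilpotent. Hence $W_i(z)$ is a field. Its monomials occur in the $q$-character of $V_i$, and the derivatives come from the nilpotent parts. By \cite{FM}, its only dominant monomial is $Y_i(z)$, which has coefficient $1$.

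\begin{ex}
If $\omega_i$ is minuscule, then $V_i$ is irreducible over $U_q(\g)$, so $G_i=1$. In type $A$ we thus recover the currents of \cite{AKOS,FF}. For $\g=\mathfrak{sl}_2$ we get the deformed Virasoro current $W_1(z)=Y_1(z)+\no{Y_1(q^2z)^{-1}}$.
\end{ex}

\begin{lem}\label{lfree}
Let $\gamma\in Q$ be dominant and $t\in H$. The series $W[t]=\tr_{V_i}\big(tR_i^D(z)\big)$ on $\Fc_\gamma$ coincides with $W_i(z)$ on $\Pi_{tx^\gamma}$.
\end{lem}

\begin{proof}
For $a\in\Hc$, let $W'[a]$ be the trace in \eqref{Wi} with $\tau$ replaced by $ax^\gamma$. By the definition of the $y_{j,n}$, these series satisfy \eqref{relh}. By \eqref{dom}, Lemma \ref{lbraid} and (C), we have $\ev{W[a]}_\gamma=\tr(ax^\gamma G_i)$, which is also the vacuum matrix element of $W'[a]$. Relations \eqref{relh} determine all matrix elements from the vacuum ones. Hence $W[a]=W'[a]$ for all $a$.
\end{proof}

\begin{pro}\label{pscr}
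If $p$ and $\tp$ are not roots of unity, the fields $W_i(z)$ commute with the screenings.
\end{pro}

\begin{proof}
Fix $j$ and write $\alpha=\alpha_j$. Choose $\gamma\in Q$ such that $\gamma$ and $\gamma\pm\alpha$ are dominant, and put $m=(\gamma,\alpha)$. Let
\[
D^-(w)=\exp\Big((q-q^{-1})\sum_{n>0}\frac{h_{j,-n}(qw)^n}{1-\tp^n}\Big),\quad
D^+(w)=\exp\Big((q-q^{-1})\sum_{n>0}\frac{h_{j,n}(qw)^{-n}}{p^n-1}\Big).
\]
These series satisfy
\[
D^-(w)\varphi_j^-(qw)=K_j^{-1}D^-(\tp w),\qquad\varphi^+_j(qw)D^+(w)=D^+(w/p)K_j .
\]
By \eqref{relh} we have
\[
D^-(w)\,W[t\,\pi_{xz}(\varphi_j^-(w))]=W[tq^{-\alpha}]\,D^-(w),\quad
W[t\,\pi_z(\varphi_j^+(w))]\,D^+(w)=D^+(w)\,W[tq^{\alpha}].
\]
Finally, \eqref{FJ} shows that on $\Fc_\gamma$, up to nonzero constants,
\[
D^-(w)e_j(w)=w^{1+m}S_j^-(w),\qquad f_j(w)D^+(w)=w^{1-m}S_j^+(w).
\]

Multiply \eqref{rele} by $tD^-(w)$ from the left and take the trace over $V_i$. With the notation $O^-(w)=D^-(w)\tr\big(tR^D\pi_{xz}(e_j(w))\big)$, we obtain on $\Fc_\gamma$
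\[
W[tq^{-\alpha}]\,D^-(w)e_j(w)-D^-(w)e_j(w)\,W[t]=t(\alpha)\,q^{-m-2}\,O^-(\tp w)-O^-(w).
\]
Put $\tau=tx^\gamma$. By Lemma \ref{lfree}, the two series $W[\cdot]$ are equal to $W_i(z)$ on $\Pi_{\tau p^\alpha}$ and on $\Pi_\tau$. Divide by $w^{1+m}$ and put $Z^-(w)=w^{-1-m}O^-(w)$. As $t(\alpha)q^{-m-2}\tp^{1+m}=\tau(\alpha)p$, we get \eqref{scr1}.

Similarly, multiply \eqref{relf} by $tD^+(w)$ from the right and take the trace. With the notation $O^+(w)=\tr\big(tR^D\pi_z(f_j(w))\big)D^+(w)$, we obtain
\[
W[t]\,f_j(w)D^+(w)-f_j(w)D^+(w)\,W[tq^{\alpha}]=t(\alpha)^{-1}O^+(w)-q^m\,O^+(w/p).
\]
This gives \eqref{scr2} with $\tau=tq^\alpha x^\gamma$ and $Z^+(w)=q^mw^{m-1}O^+(w/p)$. Since $V_i$ is finite-dimensional, $\pi(e_j(w))$ and $\pi(f_j(w))$ are annihilated by a nonzero polynomial in $w$. So the $Z^\pm(w)$ have the required form.
\end{proof}

\begin{rem}
Thus the $W_i(z)$ are the fundamental fields of \cite{FR}. For generic $p$, they are the only fields which commute with the screenings and have $Y_i(z)$ as their only dominant term. Indeed, the contraction of $Y_j(z)$ with $S_j^-(w)$ is $(1-w/pz)/(1-w/z)$. So the positive powers of $Y_j$ produce poles at $w\in q^\ZZ z$, and the negative powers produce poles at $w\in pq^\ZZ z$. Relation \eqref{scr1} matches the poles of the second kind in weight $\nu$ with those of the first kind in weight $\nu+\alpha_j$. Hence the monomials of maximal weight in any field satisfying \eqref{scr1} are dominant. Now apply this to the difference of two candidates.
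\end{rem}

\subsection{Action on tensor products}\label{s33}

Let $\Wc=\Wc_{\mathsf q,\mathsf t}(\g)$ be the algebra of operators on $\bigoplus_{\tau\in H}\Pi_\tau$ which is topologically generated by the $W_{i,n}$. This means that we allow infinite homogeneous linear combinations of monomials, provided that for each $n$ almost all of the monomials have a right factor of degree greater than $n$. The usual quadratic relations for the fields are of this form.

We say that a statement holds for \emph{generic} $\lambda$ if it holds outside a countable union of hypersurfaces.

\begin{thm}\label{mainthm}
Suppose that $p$ and $\tp$ are not roots of unity.
\begin{enumerate}
\item For generic $\lambda$ of level $c$ there exists an isomorphism of $U$-modules
\[
M(\lambda)\ot\Fc\ \cong\ \bigoplus_{\gamma\in Q}M(\lambda_\gamma)\ot\Pi_{\tau_{\lambda,\gamma}}
\]
which takes $T_i(z)$ to $1\ot W_i(z)$ for all $i$.
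\item For every highest weight module $M$ of level $c$, the assignments $W_i(z)\mapsto T_i(z)$ define a homomorphism $\Wc\to\End_U(M\ot\Fc)$. The kernels of these homomorphisms have trivial intersection.
\end{enumerate}
\end{thm}

\subsection{A proof of Theorem \ref{mainthm}}\label{s34}

We first show that the coset currents and the free fields have the same vacuum expectation values, and then that these values determine both representations. In the next two statements the level is arbitrary.

\begin{lem}\label{lcorr}
Let $\gamma\in Q$, $t\in H$ and $\tau=tx^\gamma$. Then
\begin{equation}\label{corr}
\ev{T^t_{i_1}(z_1)\cdots T^t_{i_m}(z_m)}_\gamma=\ev{W_{i_1}(z_1)\cdots W_{i_m}(z_m)}_{\Pi_\tau},
\end{equation}
where the right-hand side is the vacuum matrix element in $\Pi_\tau$. Moreover, this function of $\tau$ is invariant under the Weyl group.
\end{lem}

\begin{proof}
Write $R_{(a)}=R_{i_a}(z_a)$, $N=R_{(1)}\cdots R_{(m)}$ and $N^D=R^D_{(1)}\cdots R^D_{(m)}$. By Lemma \ref{lbraid}, the left-hand side equals $\tr_{\mathbf V}(t\ev N_\gamma)=\tr_{\mathbf V}(\tau\ev N_0)$. This is Weyl group invariant because $\ev N_0$ commutes with $U_q(\g)$. By Lemma \ref{lfree} with $\gamma=0$, the right-hand side equals $\tr_{\mathbf V}(\tau\ev{N^D}_0)$. So it suffices to conjugate $\ev N_0$ to $\ev{N^D}_0$ by an operator which preserves weights.

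The cocycle identity in \eqref{twist} defines the iterated twists $J^{(m)}$ in $m$ tensor factors. They satisfy $J^{(m+1)}=\Delta_a(J^{(m)})\,J_{a,a+1}$ for all $a$, where $\Delta_a$ is the coproduct in the factor $a$. Let $\mathbf J_a$ be the action of $J^{(m+1)}$ on
\[
V_{i_1}(xz_1)\ot\cdots\ot V_{i_a}(xz_a)\ot\Fc\ot V_{i_{a+1}}(z_{a+1})\ot\cdots\ot V_{i_m}(z_m).
\]
The operator $R_{(a)}$ intertwines the actions of $\Delta_a(J^{(m)})$. So the definition of $R^D$ gives $R_{(a)}\mathbf J_a=\mathbf J_{a-1}R^D_{(a)}$, and therefore
\begin{equation}\label{NJ}
N\,\mathbf J_m=\mathbf J_0\,N^D.
\end{equation}

All intermediate products in this computation are well-defined. Indeed, every term of $J^{(m+1)}$ has nonnegative degree on each final segment of tensor factors, while the degrees in $\Fc$ are nonpositive. In a fixed matrix element, the total exponent of $z_b,\ldots,z_m$ equals, up to a constant, the degree on the segment which starts at $V_{i_b}$ minus the degree of the vector produced by the $b$-th exchange operator. Hence only finitely many terms contribute to a given monomial in $z_1,\ldots,z_m$.

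Now take $\ev{\cdot}_0$ in \eqref{NJ}. The last tensor factor of $J^{(m+1)}$ lies in $U^+$ and the first one in $U^-$. They act by the counit on $\vac_0$ and on the dual functional, respectively. Thus
\[
\ev N_0\;J^{(m)}|_{\mathbf V(xz)}=J^{(m)}|_{\mathbf V(z)}\;\ev{N^D}_0 .
\]
Since $J^{(m)}$ has total degree zero, it depends only on the ratios $z_{a+1}/z_a$, so its two evaluations coincide. It is an invertible power series in these ratios and it preserves weights, as required.
\end{proof}

For a colored partition $\mathbf k=((i_1,k_1),\ldots,(i_m,k_m))$ of $n$, with $k_1\geqslant\cdots\geqslant k_m$ and equal parts ordered by color, put
\[
W_{-\mathbf k}=W_{i_1,-k_1}\cdots W_{i_m,-k_m}\qquad\text{and}\qquad W_{\mathbf k}=W_{i_m,k_m}\cdots W_{i_1,k_1}.
\]
Let $\Ks_n$ be the $d(n)\times d(n)$ matrix with the entries $\ev{W_{\mathbf k}W_{-\mathbf k'}}_{\Pi_\tau}$. They are Laurent polynomials in $\tau$ and $p$.

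We record a computation which will be used twice. Let $\xi$ be the weight of $\Fc_{\gamma,n}$, let $\beta=\alpha+m\delta$ be a real root, and suppose that $(\xi,\beta)=m+(\gamma,\alpha)$ equals $s-r$. Then $(\xi+r\beta,\xi+r\beta)=-2(n-rs)$ and $\lambda(K_\beta)^2q^{2\hgt\beta}=\tau_{\lambda,\gamma}(\alpha)^{-1}p^{s-r}$. Therefore,
\begin{equation}\label{dict}
\begin{gathered}
\text{the weight }\xi+r\beta\text{ has multiplicity }d(n-rs)\text{ in }\Fc,\text{ and}\\
\text{equation \eqref{wall} is equivalent to }\tau_{\lambda,\gamma}(\alpha)=p^s\tp^{-r}.
\end{gathered}
\end{equation}

\begin{pro}\label{pkac}
We have
\begin{equation}\label{kac}
\det\Ks_n=\prod_{r,s\geqslant1}\bigg(\frac{\varkappa_r^{\,\ell}}{\det A(q^r)}\prod_{\alpha>0}\Big(\tau(\alpha)+\tau(\alpha)^{-1}-p^s\tp^{-r}-p^{-s}\tp^{\,r}\Big)\bigg)^{d(n-rs)}.
\end{equation}
\end{pro}

\begin{proof}
Fix $r,s\geqslant1$. Choose $\gamma\in Q$ and $0\leqslant j\leqslant\ell$ such that $(\Lambda_0+\gamma,\alpha_j)=s-r$. One can take $j=1$, except when $\ell=1$ and $s-r$ is odd, in which case one takes $j=0$. Suppose that $\lambda$ satisfies \eqref{wall} for $\beta=\alpha_j$, so that $F_j^rv_\lambda$ is singular. By \eqref{frob}, Theorem \ref{comm} and Lemma \ref{lsing}, the kernel of $E_j^r$ in $\Fc_\gamma$ is stable under all $T_i^t(z)$, where $tx^\gamma=\tau_{\lambda,\gamma}$.

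The operator $E_j^r$ maps $\Fc_{\gamma,n}$ onto the space of weight $\xi+r\alpha_j$, because $\Fc$ is integrable and $s+r\geqslant|s-r|$. By \eqref{dict}, its kernel in $\Fc_{\gamma,n}$ has codimension $d(n-rs)$. In particular, $E_j^r\vac_\gamma=0$. Lemma \ref{lcorr} now shows that the corank of $\Ks_n$ is at least $d(n-rs)$ on the whole hypersurface $\tau(\bar\alpha_j)=p^s\tp^{-r}$. By the Weyl group invariance, $\det\Ks_n$ is divisible by
\[
\big(\tau(\alpha)-p^s\tp^{-r}\big)^{d(n-rs)}\quad\text{for all }\alpha\in\Phi.
\]
These Laurent polynomials in $\tau$ and $p$ are pairwise coprime. So $\det\Ks_n$ is divisible by the product of the $\tau$-dependent factors in \eqref{kac}.

We now compare the leading terms, ordering the monomials $\tau(\nu)$ by $(\rho,\nu)$. The total number of parts of a given color in all colored partitions of $n$ is $m_n=\sum_{r,s}d(n-rs)$. The leading term of $W_i(z)$ is $Y_i(z)$. Hence the highest monomial which can occur in $\det\Ks_n$ is $\tau(2m_n\rho)$. It is also the leading monomial of the above product. The quotient is Weyl group invariant and has no monomials with $(\rho,\nu)>0$, so it does not depend on $\tau$. It equals the determinant obtained from $\Ks_n$ by replacing each $W_i(z)$ with $Y_i(z)$ and setting $\tau=1$.

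To compute it, write $\exp\big(\sum_{k>0}y_{i,-k}z^k\big)=\sum u_{i,k}z^k$. By Wick's theorem, $Y_{-\mathbf k}\vac_0$ equals $u_{i_1,k_1}\cdots u_{i_m,k_m}\vac_0$ plus a combination of such monomials whose partitions strictly dominate $(k_1,\ldots,k_m)$. The same holds for the dual vectors. So we need the Gram determinant of the monomials in the $u_{i,k}$. If we had $[y_{i,r},y_{j,-r}]=\delta_{ij}/r$, these would be the products of complete symmetric functions with the Hall form, and the determinant would be $1$. In fact $[y_{i,r},y_{j,-r}]=\varkappa_r\big(A(q^r)^{-1}\big)_{ij}/r$. This multiplies the determinant by $\det\big(\varkappa_rA(q^r)^{-1}\big)$ to the power $\sum_sd(n-rs)$ for each $r$, which gives \eqref{kac}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
For $\beta=n\delta$, the left-hand side of \eqref{casimir} equals $p^n$ at level $c$ and $\tp^n$ at level $cq$. Hence $M(\lambda)$ and all $M(\lambda_\gamma)$ are irreducible for generic $\lambda$. In particular, $M(\lambda)$ is its own contragredient. By \eqref{frob} with $I=\emptyset$, the map $\epsilon$ identifies the singular vectors of $M(\lambda)\ot\Fc$ with $\Fc$. Comparing the characters, we obtain
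\[
M(\lambda)\ot\Fc\cong\bigoplus_\gamma M(\lambda_\gamma)\ot\Fc_\gamma.
\]
By Theorem \ref{comm} and Lemma \ref{lsing}, $T_i(z)$ acts on the summand $\gamma$ as $1\ot T_i^t(z)$, where $tx^\gamma=\tau_{\lambda,\gamma}$.

By Proposition \ref{pkac}, all $\Ks_n$ are invertible at all $\tau=\tau_{\lambda,\gamma}$ for generic $\lambda$. By \eqref{corr}, the same matrices are obtained from the $T_i^t(z)$ on $\Fc_\gamma$. The graded components of both $\Fc_\gamma$ and $\Pi_\tau$ have dimension $d(n)$. Hence both are irreducible modules over the free algebra on the coefficients of $\ell$ series. Their vacuum matrix coefficients agree by \eqref{corr}, so they are isomorphic. This proves (1).

Consider an expression in the coefficients of the fields, of the form allowed in Subsection \ref{s33}. By (1), it vanishes on $\Pi_\tau$ for generic $\tau$ if and only if it vanishes on $M(\lambda)\ot\Fc$ for generic $\lambda$. Its matrix elements are Laurent polynomials in $\tau$, respectively in $\lambda$, so ``generic'' can be replaced by ``all'' on both sides. As $T_i(z)$ is natural in $M$, this proves (2).
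\end{proof}

\section{Branching rules}\label{sec4}

In Subsection \ref{s41}, we state the quantum version of \eqref{intro1} and derive the character formula. The proof is given in Subsection \ref{s42}.

\subsection{Deformed minimal series}\label{s41}

Let $\LL(\tau)$ be the irreducible graded quotient of the submodule $\Wc\vac_0\subseteq\Pi_\tau$. It is determined by the functions \eqref{corr}, so it depends only on the Weyl group orbit of $\tau$. Conversely, $W_{i,0}$ acts on $\vac_0$ as $\tr(\tau G_i)$. This is an invariant function on $H$ with the leading term $\tau(\omega_i)$. Such functions generate the algebra of invariants, so $\LL(\tau)$ determines the orbit of $\tau$.

We treat two kinds of levels at once.
\begin{enumerate}
\item[(a)] We have $c=q^k$ for an integer $k\geqslant0$. Then $I=\{0,\ldots,\ell\}$, and $P_+(c)$ is the set of dominant $\lambda\in P$ with $(\lambda,\theta)\leqslant k$.
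\item[(b)] The numbers $c$ and $q$ are multiplicatively independent. Then $I=\{1,\ldots,\ell\}$, and $P_+(c)$ is the set of all dominant $\lambda\in P$.
\end{enumerate}
In both cases $p$ and $\tp$ are not roots of unity. We identify $\lambda\in P_+(c)$ with the character $K_\nu\mapsto q^{(\lambda,\nu)}$, $C\mapsto c$, and we denote by $L_c(\lambda)$ the irreducible quotient of $M(\lambda)$. For $j\in I$ write $\lambda(K_j)=q^{\lambda_j}$.

\begin{thm}\label{mainthm2}
For every $\lambda\in P_+(c)$ there exists an isomorphism of $U\ot\Wc$-modules
\[
L_c(\lambda)\ot\Fc\ \cong\bigoplus_{\mu\in P_+(cq),\ \mu-\lambda\in Q}L_{cq}(\mu)\ot\LL(\tau_{\lambda,\mu-\lambda}).
\]
The $\Wc$-modules in this sum are pairwise nonisomorphic. Hence every element of the commutant $\End_U(L_c(\lambda)\ot\Fc)$ agrees, on any given finite-dimensional subspace, with an element of $\Wc$.
\end{thm}

In case (a) the multiplicities are given by the Weyl--Kac formula, exactly as for $\hat\g$. Let $\hat\lambda$ and $\hat\mu$ be the affine weights of levels $k$ and $k+1$ with the finite parts $\lambda$ and $\mu$, and let $\hat\rho$ be the affine Weyl vector. We obtain the following formula.

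\begin{kor}
In case (a), the graded dimension of $\LL(\tau_{\lambda,\mu-\lambda})$ equals
\[
\prod_{n\geqslant1}(1-u^n)^{-\ell}\ \sum_{w}(-1)^{l(w)}\,u^{(\hat\mu+\hat\rho,\ \hat\lambda+\hat\rho-w(\hat\lambda+\hat\rho))},
\]
where $w$ runs over the affine Weyl group. In particular, it does not depend on $q$.
\end{kor}

\subsection{A proof of Theorem \ref{mainthm2}}\label{s42}

The standard argument with the quantum Casimir operator, see \cite[Ch.~6]{L}, applies in both cases (a) and (b). It shows that $L_c(\lambda)$ is the quotient of $M(\lambda)$ by the vectors $F_j^{\lambda_j+1}v_\lambda$ with $j\in I$, and that $L_c(\lambda)\ot\Fc$ is a direct sum of the modules $L_{cq}(\mu)$ listed in the theorem.

Fix such $\mu$ and put $\gamma=\mu-\lambda$. By \eqref{frob} and Lemma \ref{lsing}, the multiplicity space is
\[
\Omega=\bigoplus_{n\geqslant0}\Omega_n,\qquad\Omega_n=\{v\in\Fc_{\gamma,n}\,:\,E_j^{\lambda_j+1}v=0\text{ for all }j\in I\},
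\]
and $T_i(z)$ acts on it as $T_i^t(z)$, where $tx^\gamma=\tau_{\lambda,\gamma}$. The vector $\vac_\gamma$ is extremal, and its weight pairs with $\alpha_j$ to $\mu_j-\lambda_j\geqslant-\lambda_j$. Hence $\vac_\gamma\in\Omega$.

We shall vary the highest weight. Let $\lambda'$ run over the torus of all characters of $U^0$, so that the level varies as well. Let $\Sigma_n(\lambda')$ be the space of singular vectors in $M(\lambda')\ot\Fc$ which have the same affine weight as $v_{\lambda'}\ot\Fc_{\gamma,n}$. It is the kernel of a map between fixed finite-dimensional spaces, and this map depends regularly on $\lambda'$. For generic $\lambda'$ its dimension is $d(n)$ by \eqref{frob}. Therefore,
\begin{equation}\label{semi}
\dim\Sigma_n(\lambda')\geqslant d(n)\quad\text{for all }\lambda'.
\end{equation}
This argument applies to every weight space of $\Fc$. Let $\epsilon_n\colon\Sigma_n(\lambda')\to\Fc_{\gamma,n}$ be the restriction of $\epsilon$.

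\begin{lem}\label{lproj}
At $\lambda'=\lambda$, the space $\Sigma_n(\lambda)$ has dimension $d(n)$, and the image of $\epsilon_n$ is $\Omega_n$.
\end{lem}

\begin{proof}
The module $X=M(\lambda)\ot\Fc$ is freely generated over $U^-$ by $v_\lambda\ot\Fc$. So its space of coinvariants $X/\sum_jF_jX$ has dimension $d(n)$ in the given weight. We claim that $\Sigma_n(\lambda)$ embeds into it.

A vector of the given weight in $\sum_jF_jX$ lies in the submodule generated by $v_\lambda\ot\Fc_>$, where $\Fc_>$ is the sum of the weight spaces above $\Fc_{\gamma,n}$. This submodule has a finite filtration by Verma modules, whose highest weights exceed the given weight by some $\beta>0$. If it contained a nonzero singular vector of the given weight, then \eqref{casimir} would give
\[
\mu(K_\beta)^2\,q^{2\hgt\beta+(\beta,\beta)}=1
\]
for one such $\beta$. In case (b) this forces $\beta$ to have degree zero. In both cases the left-hand side is then a positive power of $q$, a contradiction. This proves the claim.

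By \eqref{semi}, $\Sigma_n(\lambda)$ maps isomorphically onto the coinvariants of $X$ of the given weight. These map onto the corresponding coinvariants of $L_c(\lambda)\ot\Fc$. By complete reducibility, the latter are identified with its singular vectors, that is, with $\Omega_n$.
\end{proof}

\begin{lem}\label{lrank}
At $\tau=\tau_{\lambda,\gamma}$, the rank of $\Ks_n$ equals $\dim\Omega_n$.
\end{lem}

\begin{proof}
By \eqref{semi} and Lemma \ref{lproj}, the spaces $\Sigma_0(\lambda')$ and $\Sigma_n(\lambda')$ form vector bundles of ranks $1$ and $d(n)$ near $\lambda$. We trivialize them. Since $\vac_\gamma\in\Omega_0$, there is a regular local section $v$ of $\Sigma_0$ such that $\epsilon(v)=\vac_\gamma$.

Define $T_{-\mathbf k}$ and $T^t_{\mathbf k}$ in the same way as $W_{-\mathbf k}$ and $W_{\mathbf k}$. Let $B\colon\CC^{d(n)}\to\Sigma_n(\lambda')$ be the map given by the vectors $T_{-\mathbf k}v$. Let $B'\colon\Fc_{\gamma,n}\to\CC^{d(n)}$ be the map given by the operators $T^t_{\mathbf k}$. By Lemmas \ref{lsing} and \ref{lcorr}, near $\lambda$ we have the factorization
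\begin{equation}\label{factor}
\Ks_n=B'\,\epsilon_n\,B
\end{equation}
into square matrices which are regular in $\lambda'$. We show that $\epsilon_n$ accounts for all zeros of $\det\Ks_n$ at $\lambda$.

By Proposition \ref{pkac}, in the local ring at $\lambda$ the function $\det\Ks_n$ is a unit times the product of those factors
\begin{equation}\label{fac}
\big(\tau_{\lambda',\gamma}(\alpha)-p^s\tp^{-r}\big)^{d(n-rs)},\qquad\alpha\in\Phi,\quad r,s\geqslant1,
\end{equation}
which vanish at $\lambda$. Here $p$ and $\tp$ are functions of $\lambda'$. Fix such a factor and put
\[
\beta=\alpha+\big(s-r-(\gamma,\alpha)\big)\delta.
\]
By \eqref{dict}, its zero set is the hypersurface \eqref{wall}. The dominant weight $\lambda$ lies on this hypersurface and $r>0$, so the root $\beta$ is positive.

By (F), for every $\lambda'$ on the hypersurface, $M(\lambda')$ has a Verma submodule $M'$ generated by a vector in $U^-_{-r\beta}v_{\lambda'}$. Apply \eqref{semi} to $M'$ and to the weight $\xi+r\beta$ of $\Fc$. By \eqref{dict}, the intersection of $\Sigma_n(\lambda')$ with $M'\ot\Fc$ has dimension at least $d(n-rs)$. This intersection is killed by $\epsilon_n$. Hence \eqref{fac} divides $\det\epsilon_n$.

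The factors \eqref{fac} are pairwise coprime, so $\det\Ks_n$ divides $\det\epsilon_n$ in the local ring. By \eqref{factor}, $\det B$ and $\det B'$ are units. Thus the rank of $\Ks_n$ at $\lambda$ equals the rank of $\epsilon_n$, which is $\dim\Omega_n$ by Lemma \ref{lproj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm2}]
By Lemma \ref{lrank}, the vectors $T^t_{-\mathbf k}\vac_\gamma$ span $\Omega_n$, and the operators $T^t_{\mathbf k}$ have no common kernel in $\Omega_n$. Hence every nonzero submodule of $\Omega$ contains $\vac_\gamma$, and $\vac_\gamma$ generates $\Omega$. So $\Omega$ is irreducible, and \eqref{corr} shows that it is isomorphic to $\LL(\tau_{\lambda,\gamma})$.

Suppose that $\tau_{\lambda,\gamma}=w\,\tau_{\lambda,\gamma'}$ for some $\gamma,\gamma'\in Q$ and some $w$ in the Weyl group. In case (a) this means that
\[
\lambda+\rho=w(\lambda+\rho)+(k+h^\vee)(\gamma-w\gamma').
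\]
The weight $\lambda+\rho$ lies in the interior of the fundamental alcove of level $k+h^\vee$, so $w=1$ and $\gamma=\gamma'$. In case (b) we get $w(\lambda+\rho)=\lambda+\rho$ and $\gamma=w\gamma'$, with the same conclusion. Hence the $\Wc$-modules are pairwise nonisomorphic. The last assertion follows from the Jacobson density theorem.
\end{proof}

\end{document}
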